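\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H_q}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\ff}{\mathfrak f}
\newcommand{\Var}{\operatorname{Var}}

\title[Exact exponents in correlated environments]{Exact fluctuation exponents for polymers and superprocesses in spatially correlated random environments}
\author{Claude}
\date{Autonomous unpublished manuscript}

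\begin{document}

\begin{abstract}
We study the Brownian directed polymer and the associated superprocess on $\R^d$, $d\ge1$. The environment is Gaussian and white in time, with spatial covariance $\kappa(1+|x-y|^2)^{-\alpha/2}$. There is an absolute constant $\alpha_0>0$ such that, for every dimension, every $\kappa>0$ and every $0<\alpha\le\alpha_0$, the logarithm of the partition function at time $T$ has standard deviation of order $T^{(2-\alpha)/(4+\alpha)}$, and the endpoint has root mean square displacement of order $T^{3/(4+\alpha)}$. The upper and lower bounds differ only by constant factors. These are the exponents predicted by Medina, Hwa, Kardar and Zhang for the KPZ equation with spatially correlated noise. For the superprocess with growth rate $r$, we deduce that the exponential rate of extinction vanishes like $(r_c-r)^{(4+\alpha)/(2+2\alpha)}$ at the critical growth rate $r_c$. The upper bounds come from a conflict between the convexity of $\theta^{-1}\log\E[Z^\theta]$ in $\theta$ and the entropy lost by pinning the endpoint.
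\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

A superprocess in a random environment, as introduced by Mytnik~\cite{Myt96}, describes a large population whose individuals diffuse, branch, and share a random birth rate that is renewed at every instant. Given the environment, the expected population solves the stochastic heat equation with multiplicative noise. For a point source, its total mass $Z_T$ is the partition function of the Brownian directed polymer of Rovira and Tindel~\cite{RT}. By time reversal, $\log Z_T$ also has the law of the height at one point of the KPZ equation started from a flat profile. We consider the spatial covariances
\[
 \kappa q(x-y),\qquad q(z)=(1+|z|^2)^{-\alpha/2},\qquad \kappa>0,\quad \alpha>0 .
\]

For the critical superprocess, Mytnik and Xiong~\cite{MX} proved local extinction in every dimension when $\alpha<2$. For $d\ge3$ and $\alpha>2$, Chen, Ren and Zhao~\cite{CRZ} obtained persistence at small $\kappa$ and local extinction at large $\kappa$. Hong, Xiong and Xu~\cite{HXX} showed that these two regimes meet at a single threshold, above which the free energy of the polymer is strictly negative. See also~\cite{CRW} for the free energy at small $\kappa$. These results locate the strong-disorder phase but do not give the scales on which the system evolves inside it. Those scales are described by two exponents: $\log Z_T$ should fluctuate by $T^\chi$, and the mass should be found at distance $T^\xi$ from its source.

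A displacement $\ell$ has kinetic cost $\ell^2/T$, and the environment at that scale offers an energy of order $(T\ell^{-\alpha})^{1/2}$. Balancing the two suggests
\begin{equation}\label{eq:flory}
 \chi=\frac{2-\alpha}{4+\alpha},\qquad \xi=\frac{3}{4+\alpha}.
\end{equation}
Medina, Hwa, Kardar and Zhang~\cite{MHKZ} derived these values by a renormalization group analysis. They are expected to be exact whenever they exceed the exponents for short-range noise, which for $d=1$ means $\alpha<1/2$; see~\cite{JTF}.

The closest rigorous result is due to Lacoin~\cite{Lac11}. Extending arguments of Petermann~\cite{Pet} and Mejane~\cite{Mej}, he proved $\xi\ge3/(4+\alpha)$ for $\alpha<\min\{2,d\}$, together with $\xi\le3/4$. The upper bound is the difficulty. Gaussian concentration gives $\Var(\log Z_T)\le\kappa T$, and the method of Benjamini, Kalai and Schramm~\cite{BKS} improves such bounds only by a logarithm. In contrast, \eqref{eq:flory} requires a gain of a power of $T$, however small $\alpha$ is. Exact exponents are known in other settings: for the exactly solvable equation with space--time white noise in $d=1$~\cite{BQS}, for certain long-range Poissonian potentials~\cite{Lac12}, and for environments of fractional Brownian type~\cite{DEP}. Ben Arous and Kivimae~\cite{BK} compute the wandering exponent of an elastic polymer after first sending the dimension to infinity.

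We prove \eqref{eq:flory}, with bounds that match up to constant factors, for all $d\ge1$, all $\kappa>0$ and all $0<\alpha\le\alpha_0$. The constant $\alpha_0$ is absolute. For $d\ge2$ we know of no earlier environment, white in time and with decaying spatial correlations, for which the strong-disorder exponents have been determined. The value of $\alpha_0$ given by the proof is very small, and we do not reach the whole predicted range of $\alpha$.

The exponent $\chi$ also governs the extinction of the population. We add a growth rate $r$ to the superprocess. As for branching random walks~\cite{CY}, the critical value $r_c$ is minus the free energy. We show that, just below $r_c$, the survival probability decays at an exponential rate of order $(r_c-r)^{1/(1-\chi)}$. This is the correlation-time exponent predicted in~\cite{TGM} for systems with multiplicative noise. The corresponding exponent is $1$ without an environment and $2$ in a spatially constant environment~\cite{BH}.

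Our argument uses W.-K. Chen's theorem~\cite{Chen} that $\theta^{-1}\log\E e^{\theta Y}$ is convex in $\theta$ when $Y$ is a convex function of Gaussian variables. It also uses the shear invariance of the environment, known in physics as statistical tilt symmetry~\cite{SVBO}. The coarse graining of fractional moments follows Comets and Vargas~\cite{CV} and the finite-volume criterion in~\cite{HXX}. The control of the mean by upper deviations is in the spirit of Alexander~\cite{Ale}. The lower bounds use the projection on the first Wiener chaos, as in~\cite{WA}. The new step is to apply the convexity to the \emph{point-to-point} partition function and to play it against the entropy of the endpoint. This yields a fixed gain over the Gaussian bound at every scale.

\section{Preliminaries and main results}\label{sec:main}

Let $\cH$ be the Hilbert space generated by vectors $\eta_x$, $x\in\R^d$, with $\langle\eta_x,\eta_y\rangle_{\cH}=q(x-y)$. Let $\cW$ be a cylindrical Brownian motion on $\cH$, with law $\Pp$ and expectation $\E$. For a continuous path $b$, put
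\[
 \cE_{s,t}(b)=\exp\Bigl\{\sqrt\kappa\int_s^t\langle\eta_{b_u},d\cW_u\rangle_{\cH}-\frac\kappa2(t-s)\Bigr\}.
\]
We use jointly measurable versions throughout. Let $p_t(x)=(2\pi t)^{-d/2}e^{-|x|^2/(2t)}$. Write $E^B$ for expectation over a standard Brownian motion $B$ started at $0$, and $E^{\rm br}_{x,y}$ for expectation over a Brownian bridge from $x$ to $y$ on the relevant time interval. Define
\[
 R_{s,t}(x,y)=\log E^{\rm br}_{x,y}\,\cE_{s,t}(B),\qquad
 \cK_{s,t}(x,y)=p_{t-s}(y-x)\,e^{R_{s,t}(x,y)} .
\]
These kernels have mean $p_{t-s}(y-x)$, are independent over disjoint time intervals, and satisfy $\cK_{s,u}(x,z)=\int\cK_{s,t}(x,y)\cK_{t,u}(y,z)\,dy$ almost surely. Set
\[
 Z_{s,t}(x)=\int\cK_{s,t}(x,y)\,dy,\qquad Z_T=Z_{0,T}(0),\qquad R_T=R_{0,T}(0,0).
\]
The polymer expectation is $\langle G\rangle_T=E^B[G(B)\,\cE_{0,T}(B)]/Z_T$.

If $h$ is a deterministic continuous path, the field $b\mapsto\cE_{s,t}(b+h)$ has the same law as $b\mapsto\cE_{s,t}(b)$, because the Gaussian exponents have the same covariance. Taking $h$ affine gives, for fixed $x',y'$,
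\begin{equation}\label{eq:stationary}
 \bigl(R_{s,t}(x+x',y+y')\bigr)_{x,y}\ \stackrel{\rm law}{=}\ \bigl(R_{0,t-s}(x,y)\bigr)_{x,y}.
\end{equation}
Now let $E$ be $E^B$ or $E^{\rm br}_{0,0}$ on $[0,T]$, and let $h$ belong to the corresponding Cameron--Martin space. Then
\begin{equation}\label{eq:shear}
 E\Bigl[\cE_{0,T}(B)\,e^{\int_0^T\dot h\cdot dB-\frac12\int_0^T|\dot h|^2dt}\Bigr]
 =E\,\cE_{0,T}(B+h)\ \stackrel{\rm law}{=}\ E\,\cE_{0,T}(B).
\end{equation}

For a random variable $Y$, write $\Phi_\theta(Y)=\theta^{-1}\log\E e^{\theta Y}$ for $\theta>0$ and $\Phi_0(Y)=\E Y$. Lemma~\ref{lem:lyapunov} shows that the limits
\begin{equation}\label{eq:phi}
 \ff=\lim_{T\to\infty}\frac{\E\log Z_T}{T},\qquad
 \phi(\theta)=\lim_{T\to\infty}\frac{\Phi_\theta(\log Z_T)}{T}-\ff,\qquad 0\le\theta\le1,
\end{equation}
exist. The number $\ff$ is the free energy. The symbols $c,C$ denote positive finite constants that may depend on $d,\alpha,\kappa$ and may change from line to line.

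The first theorem identifies the exponents of the polymer.

\begin{theorem}[Exact exponents]\label{thm:main}
There is an absolute constant $\alpha_0\in(0,1/2]$ with the following property. Let $d\ge1$, $\kappa>0$ and $0<\alpha\le\alpha_0$, and define $\chi,\xi$ by \eqref{eq:flory}. Then the following statements hold for all $T\ge1$ and $\theta\in[0,1]$.
\begin{enumerate}
\item We have
\[
 cT^{2\chi}\le\Var(\log Z_T)\le CT^{2\chi},\qquad 0\le\ff T-\E\log Z_T\le CT^\chi .
\]
The variables $T^{-\chi}(\log Z_T-\ff T)$ are tight, and none of their limit laws is a point mass.
\item The endpoint satisfies
\[
 cT^{2\xi}\le\E\bigl|\langle B_T\rangle_T\bigr|^2\le\E\bigl\langle|B_T|^2\bigr\rangle_T\le CT^{2\xi}.
\]
\item The fractional moments satisfy
\[
 c\,\theta^{1/\chi}\le\lim_{t\to\infty}\frac1t\log\E[Z_t^\theta]-\theta\ff\le C\theta^{1/\chi}.
\]
\end{enumerate}
For $\alpha>\alpha_0$, the three upper estimates remain valid with the exponents that correspond to $\alpha_0$.
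\end{theorem}

For $r\in\R$, let $X$ be the superprocess with growth rate $r$ in the environment $\cW$. Denote by $\Pp^r_\mu$ its law, averaged over the environment, when $X_0$ is the finite measure $\mu$. It is a Markov process for which the zero measure is absorbing. For bounded $f\ge0$ it satisfies
\begin{equation}\label{eq:laplace}
 \E^r_\mu\bigl[e^{-X_T(f)}\mid\cW\bigr]=e^{-\mu(\psi_0)},
\end{equation}
where $\psi\ge0$ is the solution of the backward log-Laplace equation
\begin{equation}\label{eq:loglaplace}
 \psi_s(x)=e^{r(T-s)}\!\int\cK_{s,T}(x,y)f(y)\,dy
 -\frac12\int_s^Te^{r(t-s)}\!\int\cK_{s,t}(x,y)\psi_t(y)^2\,dy\,dt .
\end{equation}
The construction in \cite{MX} is written for $r=0$; the bounded linear term passes through it unchanged. The second theorem concerns the approach to the critical growth rate.

\begin{theorem}[The critical exponent for extinction]\label{thm:extinction}
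Let $d\ge1$, $\kappa>0$ and $0<\alpha\le\alpha_0$. Put $r_c=-\ff$ and $\nu=(4+\alpha)/(2+2\alpha)$. Then $r_c>0$. If $r\ge r_c$, then $t^{-1}\log\Pp^r_{\delta_0}(X_t\ne0)\to0$. There is $\varepsilon_0>0$ such that, whenever $0<r_c-r\le\varepsilon_0$,
\begin{align*}
 -C(r_c-r)^\nu&\le\liminf_{t\to\infty}\frac1t\log\Pp^r_{\delta_0}(X_t\ne0)\\
 &\le\limsup_{t\to\infty}\frac1t\log\Pp^r_{\delta_0}(X_t\ne0)\le-c(r_c-r)^\nu .
\end{align*}
\end{theorem}

\medskip
\noindent\textbf{Proof strategy and key identities.}
Both theorems follow from an upper bound on $\phi(\theta)$ for small $\theta$. The central objects are
\begin{equation}\label{eq:F}
 F_T(\theta)=\Phi_\theta(R_T)-\ff T,\qquad
 \Delta_T=-F_T(0),\qquad
 D_T(\theta)=\theta\bigl[T\phi(\theta)-F_T(\theta)\bigr].
\end{equation}
With $\lambda(\theta)=\theta(\ff+\phi(\theta))$, the last definition reads
\begin{equation}\label{eq:cost}
 \E e^{\theta R_T}=e^{\lambda(\theta)T-D_T(\theta)} .
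\end{equation}
Thus $D_T(\theta)$ is the cost, in the moment of order $\theta$, of pinning the endpoint.

We establish three facts. First, $F_T$ is convex. Second, the cost is at most logarithmic in $T$, measured in units of the time $d/(\theta\phi(\theta))$. Third, if $\phi(\theta)$ is much larger than \eqref{eq:flory} predicts, the cost is at least $d$ at a bounded multiple of that time. Since
\[
 F_T(\theta)=T\phi(\theta)-D_T(\theta)/\theta,
\]
the last two facts produce a concave correction to $T\phi$. Convexity of $F_T$ then prevents $\phi$ from being nearly linear on a range $[\theta,(2K-1)\theta]$, where $K$ is an absolute constant. On the other hand, the desired bound is $\phi(\theta)\le C\theta^\gamma$ with $\gamma$ close to $1$. At a point where such a bound first fails, $\phi$ must be nearly linear on exactly this kind of range.

Section~\ref{sec:convexity} collects the Gaussian tools. Section~\ref{sec:cost} proves the two bounds on the cost, and Section~\ref{sec:upper} combines them. Section~\ref{sec:consequences} derives the fluctuation and extinction estimates and completes the proofs of the two theorems.

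\section{Convexity in the order of the moment}\label{sec:convexity}

Let $P$ be a nonzero finite measure on $C([0,T];\R^d)$. We call
\[
 Y=\log\int\cE_{0,T}(b)\,P(db)
\]
a \emph{log-partition function}. Let $\langle\cdot\rangle_P$ be the associated Gibbs expectation, and let $\mu_t$ be the law of $b_t$ under $\E\langle\cdot\rangle_P$. For a finite signed measure $\mu$, put $\|\mu\|_q^2=\iint q(x-y)\,\mu(dx)\mu(dy)$. Part (1) of the next lemma is due to Chen~\cite{Chen}; we include a short proof.

\begin{lemma}\label{lem:gaussian}
Let $Y$ and $Y'$ be log-partition functions on $[0,T]$, associated with $P$ and $P'$.
\begin{enumerate}
\item The function $\theta\mapsto\Phi_\theta(Y)$ is nondecreasing and convex on $[0,\infty)$. In particular,
\begin{equation}\label{eq:tangent}
 \Phi_\theta(Y)\ge\E Y+\frac\theta2\Var Y .
\end{equation}
\item If $\inf_t|b_t-b'_t|\ge L$ for $P\otimes P'$-almost every $(b,b')$, then for $a\ge0$,
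\[
 \E e^{a(Y+Y')}\le\exp\bigl\{a^2\kappa T(1+L^2)^{-\alpha/2}\bigr\}\,\E e^{aY}\,\E e^{aY'} .
\]
\item We have
\[
 \Var Y\ge\kappa\int_0^T\|\mu_t\|_q^2\,dt,\qquad
 \Var(Y-Y')\ge\kappa\int_0^T\|\mu_t-\mu'_t\|_q^2\,dt .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Assume without loss that $P$ is a probability measure. Let $g_1,g_2,\dots$ be the Gaussian coordinates of the noise in an orthonormal basis of $L^2([0,T];\cH)$. Let $a_j(b)$ be the coordinates of $t\mapsto\sqrt\kappa\,\eta_{b_t}$, so that $\sum_ja_j(b)^2=\kappa T$. Then
\[
 Y_n:=\log\E[e^Y\mid g_1,\dots,g_n]
 =\log\int\exp\Bigl\{\sum_{j\le n}\bigl(a_j(b)g_j-\tfrac12a_j(b)^2\bigr)\Bigr\}P(db)
\]
equals $G_n(g_1,\dots,g_n)$ for a smooth, convex, $\sqrt{\kappa T}$-Lipschitz function $G_n$. Jensen's inequality gives $-\kappa T/2\le\E Y_n\le0$. By Gaussian concentration, $\sup_n\E e^{a|Y_n|}<\infty$ for every $a$. Since $Y_n\to Y$ almost surely, $Y$ has all exponential moments, and $\Phi_\theta(Y_n)\to\Phi_\theta(Y)$.

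Let $\beta$ be a standard Brownian motion in $\R^n$. The variational formula of Bou\'e and Dupuis~\cite{BD} and Borell~\cite{Bor}, with the drift written as $\theta u$, states that
\[
 \Phi_\theta(Y_n)=\sup_u\E\Bigl[G_n\Bigl(\beta_1+\theta\int_0^1u_t\,dt\Bigr)-\frac\theta2\int_0^1|u_t|^2dt\Bigr].
\]
The supremum is over bounded progressively measurable $u$. Each expectation on the right is convex in $\theta$. Hence $\Phi_\theta(Y_n)$ and its limit are convex. Monotonicity is H\"older's inequality. The right derivative at $0$ is $\frac12\Var Y$, which gives \eqref{eq:tangent}.

The Malliavin gradient $\nabla Y$ is the element $t\mapsto\sqrt\kappa\langle\eta_{b_t}\rangle_P$ of $L^2([0,T];\cH)$. For (2), take an independent copy $\cW'$ of the noise and set
\[
 k(u)=\E\exp\bigl\{aY(\cW)+aY'\bigl(u\cW+\sqrt{1-u^2}\,\cW'\bigr)\bigr\},\qquad 0\le u\le1 .
\]
By Gaussian integration by parts, $k'(u)$ is the same expectation with the additional factor $a^2\langle\nabla Y,\nabla Y'\rangle$. The inner product is an average of $\kappa\int_0^Tq(b_t-b'_t)\,dt$, so it is at most $\kappa T(1+L^2)^{-\alpha/2}$. Integrating the bound on $k'/k$ proves (2). Finally, projection on the first Wiener chaos gives $\Var G\ge\|\E\nabla G\|^2$. Applying this to $G=Y$ and to $G=Y-Y'$ proves (3).
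\end{proof}

\begin{lemma}\label{lem:lyapunov}
The limits in \eqref{eq:phi} exist, and $-\kappa/2\le\ff\le0$. The functions $\phi$ and $F_T$ are convex on $[0,1]$. Moreover, for $0\le\theta\le1$ and $T>0$,
\begin{gather}
 0\le\phi(\theta)\le\theta\phi(1)=-\theta\ff\le\kappa\theta/2,\qquad 0\le\Delta_T\le\kappa T/2,\label{eq:basic}\\
 F_T(\theta)\le\Phi_\theta(\log Z_T)-\ff T\le T\phi(\theta).\label{eq:ceiling}
\end{gather}
In particular, $D_T(\theta)\ge0$.
\end{lemma}

\begin{proof}
Given the noise up to time $T$, the ratio $Z_{T+S}/Z_T$ is an average of the variables $Z_{T,T+S}(x)$, each of which has the law of $Z_S$. Concavity of $x^\theta$ and of $\log x$ shows that $T\mapsto\Phi_\theta(\log Z_T)$ is superadditive for $0\le\theta\le1$. This function lies in $[-\kappa T/2,0]$, so the limits in \eqref{eq:phi} exist and are suprema. This proves the second inequality in \eqref{eq:ceiling}.

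The identity $Z_T=\int p_T(y)e^{R_{0,T}(0,y)}dy$, together with \eqref{eq:stationary} and the same concavity, gives the first inequality. Convexity of $\phi$ and $F_T$ follows from Lemma~\ref{lem:gaussian}. Finally, \eqref{eq:basic} follows from $\phi(0)=0$, $\E Z_T=1$ and $\E R_T\ge-\kappa T/2$.
\end{proof}

\section{The cost of pinning the endpoint}\label{sec:cost}

\subsection{An upper bound for the cost}
We decompose a long polymer using spatial windows of width $\sqrt{s/\theta}$. With this width, the loss per block is $\theta^{-1}\log(T/s)$ rather than $\theta^{-1}\log T$. This is what makes the estimate uniform over scales.

\begin{lemma}\label{lem:window}
For $0<\theta\le1$, $s\ge2$ and $T\ge4s$,
\begin{equation}\label{eq:window}
 F_T(\theta)\ge(T-2s)\phi(\theta)-2\Delta_s-\frac{3d}{\theta}\log\frac Ts-d\log(2\pi s)-\frac\kappa2 .
\end{equation}
\end{lemma}

\begin{proof}
Put $w(x)=e^{-|x|^2/(2s)}$ and $\mathbb L=\sqrt{s/\theta}\,\Z^d$. If $z\in\mathbb L$ is closest to $y$, then $|y-z|^2\le ds/(4\theta)$. Since $|x-z|^2\le2|x-y|^2+2|y-z|^2$ and $s\ge2$,
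\[
 w(x-z)w(y-z)\ge e^{-|x-y|^2/s-3|y-z|^2/(2s)}\ge e^{-d/\theta}e^{-|x-y|^2/2}.
\]
Consequently,
\begin{equation}\label{eq:partition}
 p_1(x-y)\le e^{d/\theta}\sum_{z\in\mathbb L}w(x-z)w(y-z),\qquad
 1\le e^{d/\theta}\sum_{z\in\mathbb L}w(y-z).
\end{equation}
Also $p_1\le w$. Define
\[
 J(z,z')=\iint w(x-z)\,\cK_{s,T-s}(x,y)\,w(y-z')\,dx\,dy .
\]

Let $t_n=n(T-2s+1)$. Divide $[0,t_n]$ into $n$ blocks of length $T-2s$, each preceded by an interval of length one. Let $\widetilde Z$ be the conditional expectation of $Z_{t_n}$ given the noise in the blocks. It is obtained by replacing the kernel on each unit interval by $p_1$, and $\E Z_{t_n}^\theta\le\E\widetilde Z^\theta$ by Jensen's inequality. We apply $p_1\le w$ to the first unit interval, the first bound in \eqref{eq:partition} to the others, and the second bound to the final endpoint. This gives
\[
 \widetilde Z\le e^{nd/\theta}\sum_{z_1,\dots,z_n\in\mathbb L}\ \prod_{j=1}^nJ_j(z_{j-1},z_j),\qquad z_0=0,
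\]
where $J_1,\dots,J_n$ are independent copies of $J$. Use subadditivity of $x^\theta$ and translation invariance, and let $n\to\infty$. We obtain
\begin{equation}\label{eq:finitevolume}
 (T-2s+1)\lambda(\theta)\le d+\log\sum_{z\in\mathbb L}\E[J(0,z)^\theta].
\end{equation}

We next compare $J$ with the point-to-point kernel. By composition,
\[
 \cK_{0,T}(0,z)=(2\pi s)^{-d}\iint w(x)\,\cK_{s,T-s}(x,y)\,w(y-z)\,
 e^{R_{0,s}(0,x)+R_{T-s,T}(y,z)}\,dx\,dy .
\]
Condition on the noise in $[s,T-s]$. Apply Jensen's inequality to the normalized integral over $(x,y)$, and then to the remaining noise. By \eqref{eq:stationary}, both terms in the exponent have mean $\E R_s$. Hence
\[
 p_T(z)^\theta\,\E e^{\theta R_T}=\E[\cK_{0,T}(0,z)^\theta]
 \ge(2\pi s)^{-d\theta}e^{2\theta\E R_s}\,\E[J(0,z)^\theta].
\]
Since $T/s\ge4$,
\[
 \sum_{z\in\mathbb L}p_T(z)^\theta\le\sum_{k\in\Z^d}e^{-s|k|^2/(2T)}
 \le\bigl(1+\sqrt{2\pi T/s}\,\bigr)^d\le(T/s)^{2d},
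\]
and $d\le d\log(T/s)$. Substituting in \eqref{eq:finitevolume} and dividing by $\theta$ gives
\[
 (T-2s+1)(\ff+\phi(\theta))\le\frac{3d}{\theta}\log\frac Ts+d\log(2\pi s)-2(\ff s-\Delta_s)+F_T(\theta)+\ff T .
\]
Now \eqref{eq:window} follows from $\phi\ge0$ and $\ff\ge-\kappa/2$.
\end{proof}

The term $\Delta_s$ in \eqref{eq:window} can be bounded using values of $\phi$ that correspond to times no larger than $s$.

\begin{lemma}\label{lem:mean}
Let $1\le\gamma\le2$, $\chi=1/(1+\gamma)$, $A\ge\max\{1,(512\kappa)^3\}$ and $0\le\theta_0<1$. Suppose that $\phi(\theta)\le dA\theta^\gamma$ for $\theta_0\le\theta\le1$. Then
\[
 \Delta_T\le100\,d\,(AT)^\chi\qquad\text{whenever }\theta_0(AT)^\chi\le1 .
\]
\end{lemma}

\begin{proof}
Note that $1/3\le\chi\le1/2$. If $T\le1024$, then \eqref{eq:basic} gives $\Delta_T\le512\kappa T^\chi\le(AT)^\chi$.

Let $T>1024$ satisfy $\theta_0(AT)^\chi\le1$, and put $s=T/512$. By induction we may assume the bound at time $s$. Set $\theta=(AT)^{-\chi}$, so that $\theta_0\le\theta\le1/2$ and $AT\theta^\gamma=1/\theta$. Convexity of $F_T$ gives $\Delta_T\le F_T(2\theta)-2F_T(\theta)$. By \eqref{eq:ceiling} and \eqref{eq:window},
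\[
 \Delta_T\le\frac{4d}{\theta}+4\Delta_s+\frac{6d}{\theta}\log512+2d\log(2\pi s)+\kappa .
\]
Here $\log(2\pi s)\le\log T\le3T^{1/3}\le3/\theta$ and $\kappa\le A^{1/3}\le1/\theta$. Therefore $\Delta_T\le4\Delta_s+50d/\theta$. The induction hypothesis gives $4\Delta_s\le400d\cdot512^{-\chi}/\theta\le50d/\theta$, which completes the induction.
\end{proof}

\subsection{A lower bound for the cost}
We first show that the moment of order $\theta$ is carried by paths that stay within distance of order $\sqrt{dT/\theta}$. No bound on the fluctuations is needed for this.

\begin{lemma}\label{lem:tube}
Let $0<\theta\le1$, $T>0$ and $L=16\sqrt{dT/\theta}$. Put
\[
 R_T^L=\log E^{\rm br}_{0,0}\bigl[\cE_{0,T}(B)\mathbf 1_{\{\sup_t|B_t|\le L\}}\bigr].
\]
Then $\E e^{\theta R_T^L}\ge\frac12\E e^{\theta R_T}$.
\end{lemma}

\begin{proof}
For $n\ge0$ and $0\le k<2^n$, let $h_{n,k}$ be the symmetric tent function on $[k2^{-n}T,(k+1)2^{-n}T]$ with $\int\dot h_{n,k}^2\,dt=1$. Its height is $\frac12\sqrt T\,2^{-n/2}$. The bridge has the uniformly convergent expansion $B=\sum_{n,k}\zeta_{n,k}h_{n,k}$, where $\zeta_{n,k}=\int\dot h_{n,k}\,dB\in\R^d$.

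Choose a $\frac12$-net $\mathcal N$ of the unit sphere with at most $5^d$ points. Then $|\zeta|\le2\max_{u\in\mathcal N}u\cdot\zeta$ for every $\zeta\in\R^d$. Set $a_n=2\sqrt{d(n+2)/\theta}$. If $u\cdot\zeta_{n,k}\le a_n$ for all $u\in\mathcal N$ and all $n,k$, then
\[
 \sup_t|B_t|\le2\sqrt{dT/\theta}\,\sum_{n\ge0}\sqrt{n+2}\;2^{-n/2}\le L .
\]
We have $\mathbf 1_{\{u\cdot\zeta>a\}}\le e^{-a^2/2}e^{au\cdot\zeta-a^2/2}$. Thus \eqref{eq:shear}, with $h=a_nh_{n,k}u$, gives
\[
 \E\Bigl[\bigl(E^{\rm br}_{0,0}[\cE_{0,T}(B)\mathbf 1_{\{u\cdot\zeta_{n,k}>a_n\}}]\bigr)^\theta\Bigr]
 \le e^{-2d(n+2)}\,\E e^{\theta R_T}.
\]
By subadditivity of $x^\theta$,
\[
 \E e^{\theta R_T}\le\E e^{\theta R_T^L}+\E e^{\theta R_T}\sum_{n\ge0}5^d\,2^ne^{-2d(n+2)} .
\]
The last sum is at most $5e^{-4}/(1-2e^{-2})<1/2$.
\end{proof}

A longer polymer can choose among many disjoint tubes. If pinning had no cost, this choice would make the moment grow faster than $e^{\lambda(\theta)T}$. The next proposition is the only place in the proof of the upper bounds where the decay of $q$ is used. Fix
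\[
 M=1200>8e^5 .
\]

\begin{proposition}\label{prop:entropy}
Let $0<\theta\le1$ satisfy $\phi(\theta)>0$. Put
\[
 T=\frac{20d}{\theta\phi(\theta)},\qquad S=(48M)^2\,T .
\]
Suppose that
\begin{equation}\label{eq:hypotheses}
 T\ge1,\qquad \kappa\theta^2T(1+T/\theta)^{-\alpha/2}\le4,\qquad S^{2d\theta}\le2 .
\end{equation}
Then $\max\{D_T(\theta),D_S(\theta)\}\ge d$.
\end{proposition}

\begin{proof}
Write $\lambda=\lambda(\theta)$, and suppose that both costs are smaller than $d$. Let $L=16\sqrt{dT/\theta}$. By comparing volumes, a maximal $3L$-separated subset of the ball of radius $3LM$ has at least $N=M^d$ points. Choose $N$ of them, $x_1,\dots,x_N$, and set
\[
 V_i=\Bigl(E^{\rm br}_{x_i,x_i}\bigl[\cE_{0,T}(B)\mathbf 1_{\{\sup_t|B_t-x_i|\le L\}}\bigr]\Bigr)^{\theta/2}.
\]
By Lemma~\ref{lem:tube} and \eqref{eq:cost}, the common value $m=\E V_i^2$ satisfies $m\ge\frac12e^{\lambda T-d}$.

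For $i\ne j$, the two tubes are at distance at least $L\ge\sqrt{T/\theta}$. We apply Lemma~\ref{lem:gaussian}(2) with $a=\theta/2$, and then \eqref{eq:hypotheses}, \eqref{eq:ceiling} and $\phi(\theta/2)\le\phi(\theta)/2$. This gives
\[
 \E[V_iV_j]\le e\,\bigl(\E e^{\theta R_T/2}\bigr)^2
 \le e^{1+\theta T(\ff+\phi(\theta)/2)}=e^{1+\lambda T-10d}.
\]
Hence $N\,\E[V_iV_j]\le2e(Me^{-9})^dm\le m$. Since $\max_iV_i^2\ge\sum_iV_i^2-\sum_{i<j}V_iV_j$, we obtain
\begin{equation}\label{eq:maximum}
 \E\max_ie^{\theta R_{0,T}(x_i,x_i)}\ge\E\max_iV_i^2\ge\frac{Nm}{2}\ge\frac{M^d}{4}e^{\lambda T-d}.
\end{equation}

Now place this block between two blocks of length $S$. By composition,
\[
 e^{R_{2S+T}}=\iint\pi(x,y)\,
 e^{R_{0,S}(0,x)+R_{S,S+T}(x,y)+R_{S+T,2S+T}(y,0)}\,dx\,dy,
\]
where $\pi(x,y)=p_S(x)p_T(y-x)p_S(y)/p_{2S+T}(0)$. Let $Q=[0,1]^d$. The cubes $x_i+Q$ are disjoint, and $(3LM)^2=Sd/\theta$. For $x,y\in x_i+Q$,
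\begin{align*}
 \pi(x,y)&\ge(2\pi S)^{-3d/2}\exp\Bigl\{-\frac{(3LM+\sqrt d\,)^2}{S}-\frac d{2T}\Bigr\}\\
 &\ge(2\pi S)^{-3d/2}e^{-d}e^{-2d/\theta}\ge S^{-2d}e^{-2d/\theta}.
\end{align*}
Restrict the integral to $\bigcup_i(x_i+Q)^2$ and write it as an integral over $(x,y)\in Q^2$ of a sum over $i$. For each $(x,y)$, keep only an index $i$ that maximizes $R_{S,S+T}(x_i+x,x_i+y)$. This index is independent of the noise in the two outer blocks. Concavity of $x^\theta$ on the probability space $Q^2$, together with \eqref{eq:stationary}, gives
\[
 \E e^{\theta R_{2S+T}}\ge S^{-2d\theta}e^{-2d}\,\bigl(\E e^{\theta R_S}\bigr)^2\,
 \E\max_ie^{\theta R_{0,T}(x_i,x_i)} .
\]
The left side is at most $e^{\lambda(2S+T)}$ by \eqref{eq:ceiling}. On the right, use \eqref{eq:hypotheses}, \eqref{eq:maximum} and $\E e^{\theta R_S}\ge e^{\lambda S-d}$. We find $(Me^{-5})^d\le8$, contrary to the choice of $M$.
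\end{proof}

\section{Growth of small fractional moments}\label{sec:upper}

We now fix the absolute constants. Put $\Lambda_0=20(48M)^2$. Choose $K\ge2$ such that
\begin{equation}\label{eq:K}
 \frac2K+200K^{-2/3}+\frac3K\log(\Lambda_0K^2)\le\frac18 .
\end{equation}
The function $\gamma(a)=(2+2a)/(2-a)$ increases from $1$ to $2$ as $a$ increases from $0$ to $1/2$. Choose $\alpha_0\in(0,1/2]$ such that
\begin{equation}\label{eq:alpha0}
 \Lambda_0\bigl[(2K-1)^{\gamma(\alpha_0)}-(2K-1)\bigr]<\frac12 .
\end{equation}
For the rest of the paper, let
\[
 \bar\alpha=\min\{\alpha,\alpha_0\},\qquad \gamma=\gamma(\bar\alpha),\qquad
 \chi=\frac1{1+\gamma}=\frac{2-\bar\alpha}{4+\bar\alpha},\qquad
 \xi=\frac{1+\chi}{2}=\frac{3}{4+\bar\alpha}.
\]

\begin{proposition}\label{prop:upper}
For all $d\ge1$, $\alpha>0$ and $\kappa>0$, there is $C<\infty$ such that
\[
 \phi(\theta)\le C\theta^\gamma\quad(0\le\theta\le1),\qquad \Delta_T\le CT^\chi\quad(T>0).
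\]
\end{proposition}

\begin{proof}
The second bound follows from the first by Lemma~\ref{lem:mean} with $\theta_0=0$. Suppose that the first bound fails for every $C$.

Then, for each $A$, there is $\theta\in(0,1]$ with $\phi(\theta)\ge dA\theta^\gamma$. By \eqref{eq:basic}, every such $\theta$ satisfies $\theta^{\gamma-1}\le\kappa/(2dA)$. Since $\gamma>1$ and $\phi$ is continuous on $(0,1)$, for large $A$ there is a largest such point $\theta_0$. It satisfies
\begin{equation}\label{eq:record}
 \phi(\theta_0)=dA\theta_0^\gamma,\qquad \phi(\theta)\le dA\theta^\gamma\quad(\theta_0\le\theta\le1).
\end{equation}
Define
\[
 T_0=\frac{d}{\theta_0\phi(\theta_0)}=\frac{1}{A\theta_0^{1+\gamma}} .
\]
For $A\ge1$ we have $2d/(\kappa\theta_0^2)\le T_0\le\theta_0^{-3}$. Thus, as $A\to\infty$,
\begin{equation}\label{eq:limits}
 \theta_0\to0,\qquad T_0\to\infty,\qquad \theta_0\log T_0\to0 .
\end{equation}

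We apply Proposition~\ref{prop:entropy} at $\theta_0$, for which $T=20T_0$ and $S=\Lambda_0T_0$. For large $A$, the first and third conditions in \eqref{eq:hypotheses} hold by \eqref{eq:limits}. For the second, note that $(1+\gamma)(1-\bar\alpha/2)=2+\bar\alpha/2$. Hence
\[
 \kappa\theta_0^2T(1+T/\theta_0)^{-\alpha/2}
 \le\kappa\theta_0^{2+\bar\alpha/2}T^{1-\bar\alpha/2}
 =\kappa(20/A)^{1-\bar\alpha/2}\longrightarrow0 .
\]
Consequently, for each large $A$ there is $\Lambda\in\{20,\Lambda_0\}$ such that $D_{\Lambda T_0}(\theta_0)\ge d$.

Consider the convex function
\[
 G(x)=\frac{\theta_0}{d}\,F_{\Lambda T_0}(x\theta_0),\qquad 1\le x\le2K-1,
\]
where $A$ is so large that $(2K-1)\theta_0\le1$. The lower bound on the cost gives
\begin{equation}\label{eq:left}
 G(1)=\Lambda-D_{\Lambda T_0}(\theta_0)/d\le\Lambda-1 .
\end{equation}
By \eqref{eq:ceiling} and \eqref{eq:record},
\begin{equation}\label{eq:right}
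 G(2K-1)\le\Lambda(2K-1)^\gamma .
\end{equation}

To bound the value at the midpoint from below, take $s=T_0/K^2$, which is at least $2$ for large $A$. Since $(AT_0)^\chi=1/\theta_0$, Lemma~\ref{lem:mean} and \eqref{eq:record} give
\[
 \theta_0\Delta_s\le100\,d\,K^{-2\chi}\le100\,d\,K^{-2/3}.
\]
Also $\phi(K\theta_0)\ge K\phi(\theta_0)$, by convexity and $\phi(0)=0$. Lemma~\ref{lem:window}, with moment order $K\theta_0$ and time $\Lambda T_0$, now yields
\[
 G(K)\ge\Lambda K-\frac2K-200K^{-2/3}-\frac3K\log(\Lambda K^2)
 -\theta_0\log(2\pi s)-\frac{\kappa\theta_0}{2d}.
\]
The last two terms tend to zero by \eqref{eq:limits}. In view of \eqref{eq:K}, for large $A$,
\begin{equation}\label{eq:middle}
 G(K)\ge\Lambda K-\tfrac14 .
\end{equation}

Substituting \eqref{eq:left}--\eqref{eq:middle} in $2G(K)\le G(1)+G(2K-1)$ gives
\[
 \tfrac12\le\Lambda\bigl[(2K-1)^\gamma-(2K-1)\bigr].
\]
This contradicts \eqref{eq:alpha0}.
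\end{proof}

\section{Fluctuations, wandering and extinction}\label{sec:consequences}

\subsection{Upper bounds for the polymer}
In this subsection $\alpha>0$ is arbitrary.

\begin{proposition}\label{prop:polymer-upper}
For $T\ge1$ and $0\le t\le T$,
\[
 0\le\ff T-\E\log Z_T\le CT^\chi,\qquad
 \Var(\log Z_T)\le CT^{2\chi},\qquad
 \E\langle|B_t|^2\rangle_T\le CT^{2\xi}.
\]
\end{proposition}

\begin{proof}
Put $\theta=T^{-\chi}$, so that $T\theta^\gamma=T^\chi$. By \eqref{eq:ceiling} and Proposition~\ref{prop:upper},
\begin{equation}\label{eq:two-sided}
 \ff T-CT^\chi\le\E\log Z_T\le\ff T,\qquad \Phi_\theta(\log Z_T)\le\ff T+CT^\chi .
\end{equation}
The variance bound follows from \eqref{eq:two-sided} and \eqref{eq:tangent}.

Let $B_t^j$ be a coordinate of $B_t$. For $v\in\R$, \eqref{eq:shear} shows that $Z_T\langle e^{vB_t^j}\rangle_T$ has the law of $e^{v^2t/2}Z_T$. Let $\mathbb V=(\theta T)^{-1/2}\Z$. By choosing $v\in\mathbb V$ closest to $x/(2T)$, we see that
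\[
 e^{x^2/(4T)}\le e^{1/(4\theta)}\sum_{v\in\mathbb V}e^{vx-v^2T},\qquad x\in\R .
\]
Subadditivity of $x^\theta$ therefore gives
\[
 \E\Bigl[\bigl(Z_T\bigl\langle e^{(B_t^j)^2/(4T)}\bigr\rangle_T\bigr)^\theta\Bigr]
 \le e^{1/4}\sum_{k\in\Z}e^{-k^2/2}\,\E Z_T^\theta\le4\,\E Z_T^\theta .
\]
Using Jensen's inequality twice and then \eqref{eq:two-sided}, we obtain
\[
 \frac{\E\langle(B_t^j)^2\rangle_T}{4T}
 \le\E\log\bigl\langle e^{(B_t^j)^2/(4T)}\bigr\rangle_T
 \le\frac{\log4}{\theta}+\Phi_\theta(\log Z_T)-\E\log Z_T\le CT^\chi .
\]
Summing over $j$ completes the proof, since $1+\chi=2\xi$.
\end{proof}

\subsection{Matching lower bounds}
From now on $\alpha\le\alpha_0$, so that $\bar\alpha=\alpha$. The polymer is confined to distance $T^\xi$, and it must therefore feel the part of the environment that varies on this scale.

\begin{proposition}\label{prop:polymer-lower}
For $T\ge1$ and $0\le\theta\le1$,
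\[
 \Var(\log Z_T)\ge cT^{2\chi},\qquad
 \E|\langle B_T\rangle_T|^2\ge cT^{2\xi},\qquad
 \phi(\theta)\ge c\,\theta^\gamma .
\]
\end{proposition}

\begin{proof}
Let $\mu_t$ be the law of $B_t$ under $\E\langle\cdot\rangle_T$. Let $\zeta_t$ be the difference of two independent samples from $\mu_t$, and write $E$ for expectation over $\zeta_t$. Proposition~\ref{prop:polymer-upper} gives
\[
 E|\zeta_t|^2\le\ell^2:=C_1T^{2\xi},\qquad 0\le t\le T,
\]
for some $C_1\ge1$. By Lemma~\ref{lem:gaussian}(3) and convexity of $x\mapsto(1+x)^{-\alpha/2}$,
\[
 \Var(\log Z_T)\ge\kappa\int_0^TE\,q(\zeta_t)\,dt\ge\kappa T(1+\ell^2)^{-\alpha/2}\ge cT^{1-\alpha\xi}=cT^{2\chi}.
\]

For the endpoint, let $\mathbf e_1$ be the first coordinate vector and set
\[
 Y(v)=\log E^B\bigl[\cE_{0,T}(B)\,e^{vB_T^1-v^2T/2}\bigr],\qquad v\in\R .
\]
This is the log-partition function of Brownian motion with drift $v\mathbf e_1$. By shear invariance, the process $Y$ is stationary, and the marginal $\mu_t^v$ associated with $Y(v)$ is the translate of $\mu_t$ by $vt\mathbf e_1$. The paths of $Y$ are smooth, and $Y'(0)=\langle B_T^1\rangle_T$. The Cauchy--Schwarz inequality, stationarity and Lemma~\ref{lem:gaussian}(3) give
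\begin{equation}\label{eq:force}
 v^2\,\E\bigl[\langle B_T^1\rangle_T^2\bigr]\ge\E\bigl[(Y(v)-Y(0))^2\bigr]
 \ge\kappa\int_0^T\|\mu_t^v-\mu_t\|_q^2\,dt .
\end{equation}
We have $q=\int_0^\infty q_u\,\varpi(du)$, where
\[
 q_u(z)=e^{-u|z|^2},\qquad \varpi(du)=\Gamma(\alpha/2)^{-1}u^{\alpha/2-1}e^{-u}\,du .
\]
Each $q_u$ is positive definite. For $u\le1/(6\ell^2)$,
\begin{align*}
 \lim_{v\to0}v^{-2}\|\mu_t^v-\mu_t\|_{q_u}^2
 &=t^2E\bigl[\bigl(2u-4u^2(\zeta_t^1)^2\bigr)e^{-u|\zeta_t|^2}\bigr]\\
 &\ge t^2(2u-6u^2\ell^2)\ge t^2u .
\end{align*}
Divide \eqref{eq:force} by $v^2$ and apply Fatou's lemma. This gives
\[
 \E\bigl[\langle B_T^1\rangle_T^2\bigr]\ge\frac{\kappa T^3}{3}\int_0^{1/(6\ell^2)}u\,\varpi(du)
 \ge cT^3\ell^{-2-\alpha}\ge cT^{2\xi},
\]
because $(4+\alpha)\xi=3$.

Finally, \eqref{eq:ceiling}, \eqref{eq:tangent} and the bounds already proved give constants $c_2,C_2$ such that
\[
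 T\phi(\theta)\ge-C_2T^\chi+c_2\theta T^{2\chi},\qquad T\ge1 .
\]
For $\theta>0$, choose $T$ by $T^\chi=\theta^{-1}\max\{1,2C_2/c_2\}$. Then $\phi(\theta)\ge C_2T^{\chi-1}=c\,\theta^\gamma$.
\end{proof}

\subsection{Survival of the superprocess}
The next lemma expresses the survival probability in terms of $\phi$. Put $\varepsilon=-\ff-r$.

\begin{lemma}\label{lem:survival}
For $0<\theta\le1$,
\begin{equation}\label{eq:survival-upper}
 \limsup_{t\to\infty}\frac1t\log\Pp^r_{\delta_0}(X_t\ne0)\le\theta(\phi(\theta)-\varepsilon).
\end{equation}
If $0<\theta\le1/2$ and $\phi(\theta)>\varepsilon$, then
\begin{equation}\label{eq:survival-lower}
 \liminf_{t\to\infty}\frac1t\log\Pp^r_{\delta_0}(X_t\ne0)\ge-2\theta(\phi(2\theta)-\varepsilon).
\end{equation}
\end{lemma}

\begin{proof}
Constants in this proof may also depend on $r$ and $\theta$. Let $\mu$ have total mass $m$. Take $f$ to be a small constant in \eqref{eq:laplace} and \eqref{eq:loglaplace}, and expand to second order. Given $\cW$, the total mass $X_T(1)$ has mean $e^{rT}\mu(Z_{0,T})$ and variance
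\[
 \int_0^Te^{rt+2r(T-t)}\iint\mu(dx)\,\cK_{0,t}(x,y)\,Z_{t,T}(y)^2\,dy\,dt .
\]
Since $\E[Z_{t,T}(y)^2]\le e^{\kappa(T-t)}$, it follows that
\begin{equation}\label{eq:branching-variance}
 \E^r_\mu\bigl[(X_T(1)-e^{rT}\mu(Z_{0,T}))^2\bigr]\le C_Tm .
\end{equation}
Conditional Jensen's inequality and \eqref{eq:ceiling} give, for $0<a\le1$,
\begin{equation}\label{eq:mass-moment}
 \E^r_{m\delta_0}[X_t(1)^a]\le m^ae^{art}\,\E Z_t^a\le m^ae^{a(\phi(a)-\varepsilon)t}.
\end{equation}

Next take $f\equiv k$ and $T=1$, and argue as in \cite[Section~5]{HXX}. The function $y(\tau)=\E\psi_{1-\tau}(x)$ does not depend on $x$. By \eqref{eq:loglaplace}, it satisfies $y'\le ry-y^2/2$. Hence $y(1)\le C$ uniformly in $k$. Letting $k\to\infty$ in \eqref{eq:laplace} gives $\Pp^r_\mu(X_1\ne0)\le Cm$. By the Markov property,
\[
 \Pp^r_{\delta_0}(X_{t+1}\ne0)\le\E^r_{\delta_0}\min\{1,CX_t(1)\}\le C\,\E^r_{\delta_0}[X_t(1)^\theta].
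\]
Together with \eqref{eq:mass-moment}, this proves \eqref{eq:survival-upper}.

Suppose now that $\phi(\theta)>\varepsilon$. We may then fix $T$ such that $e^{\theta rT}\E Z_T^\theta\ge4$. Concavity gives $\E[(e^{rT}\mu(Z_{0,T}))^\theta]\ge4m^\theta$. Using $x^\theta\ge y^\theta-|x-y|^\theta$ and \eqref{eq:branching-variance}, we obtain
\[
 \E^r_\mu[X_T(1)^\theta]\ge4m^\theta-(C_Tm)^{\theta/2}\ge2m^\theta-C'
\]
for a constant $C'$ that does not depend on $\mu$. Choose an integer $N$ with $N^\theta\ge C'$. The Markov property and induction give $\E^r_{N\delta_0}[X_{nT}(1)^\theta]\ge N^\theta$ for all $n$. By the Cauchy--Schwarz inequality and \eqref{eq:mass-moment} with $a=2\theta$,
\[
 \Pp^r_{N\delta_0}(X_{nT}\ne0)\ge\frac{N^{2\theta}}{\E^r_{N\delta_0}[X_{nT}(1)^{2\theta}]}
 \ge e^{-2\theta(\phi(2\theta)-\varepsilon)nT}.
\]
Formula \eqref{eq:laplace} and the inequality $1-e^{-Nx}\le N(1-e^{-x})$ show that the left side is at most $N\,\Pp^r_{\delta_0}(X_{nT}\ne0)$. Since the survival probability is nonincreasing in time, \eqref{eq:survival-lower} follows.
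\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\alpha_0$ as in \eqref{eq:alpha0}. Propositions~\ref{prop:upper} and~\ref{prop:polymer-upper} give the upper estimates for every $\alpha>0$. Proposition~\ref{prop:polymer-lower} gives the lower estimates for $\alpha\le\alpha_0$. For (3), note that the quantity being estimated is $\theta\phi(\theta)$ and that $1+\gamma=1/\chi$.

It remains to consider $U_T=T^{-\chi}(\log Z_T-\ff T)$. By Proposition~\ref{prop:polymer-upper} and \eqref{eq:two-sided}, both $\E U_T^2$ and $\E e^{U_T}$ are bounded. In particular, the family is tight. If $U_T$ converged in law to a constant $u$ along a sequence, uniform integrability would give $\E U_T\to u$ and $\E e^{U_T/2}\to e^{u/2}$ along that sequence. Applying \eqref{eq:tangent} with $\theta=T^{-\chi}/2$ would then yield
\[
 \tfrac14\Var U_T\le2\log\E e^{U_T/2}-\E U_T\longrightarrow0 .
\]
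This contradicts Proposition~\ref{prop:polymer-lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extinction}]
By Propositions~\ref{prop:upper} and~\ref{prop:polymer-lower}, there are constants $c_3,C_3$ such that
\[
 c_3\theta^\gamma\le\phi(\theta)\le C_3\theta^\gamma,\qquad 0\le\theta\le1 .
\]
In particular, $r_c=\phi(1)>0$. Recall that $\varepsilon=r_c-r$. If $\varepsilon\le0$, then \eqref{eq:survival-lower} applies to every $\theta\in(0,1/2]$, and letting $\theta\downarrow0$ proves the first assertion.

Let $\varepsilon>0$ be small. Taking $\theta=(\varepsilon/(2C_3))^{1/\gamma}$ in \eqref{eq:survival-upper} bounds the upper limit by $-c\,\varepsilon^{1+1/\gamma}$. Taking $\theta=(2\varepsilon/c_3)^{1/\gamma}$ in \eqref{eq:survival-lower} bounds the lower limit from below by $-C\varepsilon^{1+1/\gamma}$. Since $1+1/\gamma=\nu$, the proof is complete.
\end{proof}

\begin{thebibliography}{99}

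\bibitem{Ale} K.~S. Alexander, \emph{Approximation of subadditive functions and convergence rates in limiting-shape results}, Ann. Probab. \textbf{25} (1997), 30--55.

\bibitem{BQS} M.~Bal\'azs, J.~Quastel and T.~Sepp\"al\"ainen, \emph{Fluctuation exponent of the KPZ/stochastic Burgers equation}, J. Amer. Math. Soc. \textbf{24} (2011), 683--708.

\bibitem{BK} G.~Ben Arous and P.~Kivimae, \emph{Wandering exponents and the free energy of the high-dimensional elastic polymer}, arXiv:2605.05631.

\bibitem{BKS} I.~Benjamini, G.~Kalai and O.~Schramm, \emph{First passage percolation has sublinear distance variance}, Ann. Probab. \textbf{31} (2003), 1970--1978.

\bibitem{BH} C.~B\"oinghoff and M.~Hutzenthaler, \emph{Branching diffusions in random environment}, Markov Process. Related Fields \textbf{18} (2012), 269--310.

\bibitem{Bor} C.~Borell, \emph{Diffusion equations and geometric inequalities}, Potential Anal. \textbf{12} (2000), 49--71.

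\bibitem{BD} M.~Bou\'e and P.~Dupuis, \emph{A variational representation for certain functionals of Brownian motion}, Ann. Probab. \textbf{26} (1998), 1641--1659.

\bibitem{CRW} J.~Cao, G.~Rang and J.~Wu, \emph{Disorder thresholds and free energy of Brownian directed polymers with product and radial spatial correlations}, arXiv:2608.29501.

\bibitem{Chen} W.-K. Chen, \emph{A Gaussian convexity for logarithmic moment generating functions with applications in spin glasses}, arXiv:2311.08351.

\bibitem{CRZ} Z.-Q. Chen, Y.-X. Ren and G.~Zhao, \emph{Persistence and local extinction for superprocesses in random environments}, arXiv:2604.20094.

\bibitem{CV} F.~Comets and V.~Vargas, \emph{Majorizing multiplicative cascades for directed polymers in random media}, ALEA Lat. Am. J. Probab. Math. Stat. \textbf{2} (2006), 267--277.

\bibitem{CY} F.~Comets and N.~Yoshida, \emph{Branching random walks in space--time random environment: survival probability, global and local growth rates}, J. Theoret. Probab. \textbf{24} (2011), 657--687.

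\bibitem{DEP} B.~Dembin, D.~Elboim and R.~Peled, \emph{Minimal surfaces in strongly correlated random environments}, preprint, 2025.

\bibitem{HXX} J.~Hong, J.~Xiong and W.~Xu, \emph{A phase transition and critical persistence for superprocesses in random environments}, arXiv:2611.36845.

\bibitem{JTF} H.~K. Janssen, U.~C. T\"auber and E.~Frey, \emph{Exact results for the Kardar--Parisi--Zhang equation with spatially correlated noise}, Eur. Phys. J. B \textbf{9} (1999), 491--511.

\bibitem{Lac11} H.~Lacoin, \emph{Influence of spatial correlation for directed polymers}, Ann. Probab. \textbf{39} (2011), 139--175.

\bibitem{Lac12} H.~Lacoin, \emph{Superdiffusivity for Brownian motion in a Poissonian potential with long range correlation, I and II}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{48} (2012).

\bibitem{MHKZ} E.~Medina, T.~Hwa, M.~Kardar and Y.-C. Zhang, \emph{Burgers equation with correlated noise: renormalization-group analysis and applications to directed polymers and interface growth}, Phys. Rev. A \textbf{39} (1989), 3053--3075.

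\bibitem{Mej} O.~Mejane, \emph{Upper bound of a volume exponent for directed polymers in a random environment}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{40} (2004), 299--308.

\bibitem{Myt96} L.~Mytnik, \emph{Superprocesses in random environments}, Ann. Probab. \textbf{24} (1996), 1953--1978.

\bibitem{MX} L.~Mytnik and J.~Xiong, \emph{Local extinction for superprocesses in random environments}, Electron. J. Probab. \textbf{12} (2007), 1349--1378.

\bibitem{Pet} M.~Petermann, \emph{Superdiffusivity of directed polymers in random environment}, Ph.D. thesis, Universit\"at Z\"urich, 2000.

\bibitem{RT} C.~Rovira and S.~Tindel, \emph{On the Brownian-directed polymer in a Gaussian random environment}, J. Funct. Anal. \textbf{222} (2005), 178--201.

\bibitem{SVBO} U.~Schulz, J.~Villain, E.~Br\'ezin and H.~Orland, \emph{Thermal fluctuations in some random field models}, J. Stat. Phys. \textbf{51} (1988), 1--27.

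\bibitem{TGM} Y.~Tu, G.~Grinstein and M.~A. Mu\~noz, \emph{Systems with multiplicative noise: critical behavior from KPZ equation and numerics}, Phys. Rev. Lett. \textbf{78} (1997), 274--277.

\bibitem{WA} J.~Wehr and M.~Aizenman, \emph{Fluctuations of extensive functions of quenched random couplings}, J. Stat. Phys. \textbf{60} (1990), 287--306.

\end{thebibliography}

\end{document}
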